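# Simultaneous preperiodicity in families of polynomials and Drinfeld modules in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two marked points, in arbitrary families of polynomials over a curve in characteristic $p$, are simultaneously preperiodic infinitely often, provided the two degrees are not both powers of $p$. Wild and inseparable polynomials are allowed. We also prove the version for points of small height. For additive polynomials, we prove the analogue of the Masser–Zannier theorem for every one-parameter family of Drinfeld modules of generic characteristic.

## 1. Introduction

Let $L$ be an algebraically closed field of characteristic $p>0$, let $C$ be a smooth irreducible curve over $L$, and let $\mathbb K$ be an algebraic closure of $L(C)$.

A *pair* $(f,a)$ consists of a polynomial $f\in L(C)[x]$ of degree at least 2 and a point $a\in L(C)$. Pairs are conjugated by affine maps over $\mathbb K$. Ignoring the finitely many parameters where the pair degenerates, put
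$$\operatorname{Prep}(f,a)=\{\lambda\in C(L): a(\lambda)\text{ is preperiodic for }f_\lambda\}.$$
The pair is *passive* if $a$ is preperiodic for $f$, or if the pair is conjugate to one defined over $L$. Otherwise it is *active*. For a passive pair, $\operatorname{Prep}(f,a)$ is cofinite if $a$ is preperiodic and finite if not. The problem is to decide when two active pairs share infinitely many preperiodic parameters.

### Previous results

In characteristic zero, Masser and Zannier [MZ] solved the corresponding problem for the Legendre family of elliptic curves. Baker and DeMarco [BD1] solved it for $x^d+\lambda$ with constant marked points. After [GHT, BD2], Favre and Gauthier [FG] treated arbitrary polynomial families over a curve.

In characteristic $p$, Ghioca [Gh] treated $x^d+\lambda$ with constant marked points. He identified the main obstacle: there was no substitute for the complex analysis that turns an equality of local heights into a relation between the points. Ghioca–Hsia [GH2] and Lee–Nam [LN1, LN2] extended his result. The strongest theorem I know, [LN2], covers $f=g=f_0(x)+\lambda$ with $f_0\in\overline{\mathbb F}_p[x]$ and constant marked points.

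Ghioca and Hsia [GH1] asked for a Masser–Zannier theorem for Drinfeld modules. For monic polynomial families over $\mathbb A^1$, they showed that two non-torsion sections sharing infinitely many torsion parameters share all of them. They obtained linear dependence for constant sections of special families. Constant Drinfeld modules are treated in [Sc, BM].

### New results

**Theorem A.** *Let $(f,a)$ and $(g,b)$ be active pairs whose degrees are not both powers of $p$. Then $\operatorname{Prep}(f,a)\cap\operatorname{Prep}(g,b)$ is infinite if and only if one of the following holds.*

**(F)** *The two pairs are conjugate to pairs defined over a common subfield of $\mathbb K$ of transcendence degree 1 over $\mathbb F_p$.*

**(R)** *There are $m,n\ge1$ and nonconstant $\pi,\varpi,h\in\mathbb K[x]$ with*
$$\pi\circ f^m=h\circ\pi,\qquad \varpi\circ g^n=h\circ\varpi,\qquad \pi(a)=\varpi(b).$$

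*In both cases the two sets differ by a finite set.*

Condition (R) is the type of relation that occurs in characteristic zero. Condition (F) says that, after a finite cover, everything is pulled back from a curve over a finite field.

**Theorem A′.** *Suppose $L=\overline{k(t)}$ with $k$ algebraically closed and $t$ transcendental over $k$. Let the pairs be as in Theorem A. Suppose that (R) fails, and that (F) fails with $k$ in place of $\mathbb F_p$. Then there is $\varepsilon>0$ such that*
$$\hat h_{f_\lambda}(a(\lambda))+\hat h_{g_\lambda}(b(\lambda))\ge\varepsilon$$
*for all but finitely many $\lambda\in C(L)$.*

Constant families give a dynamical Manin–Mumford theorem. For characteristic zero see [GNY], and for related non-archimedean rigidity see [JY].

**Corollary.** *Let $f,g\in L[x]$ have degrees at least 2, not both powers of $p$. Let $V\subset\mathbb A^2$ be an irreducible curve, neither horizontal nor vertical, containing infinitely many preperiodic points of $(f,g)$. Then either $V$ is preperiodic under some $(f^m,g^n)$ with $m,n\geq 1$, or $f,g,V$ are all defined over $\overline{\mathbb F}_p$ after an affine change of each coordinate.*

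**Theorem B.** *Let $T\in L$ be transcendental over $\mathbb F_p$, and let*
$$f=Tx+c_1x^p+\dots+c_rx^{p^r}\in L(C)[x],\qquad r\ge 1,\quad c_r\ne0 .$$
*Let $\operatorname{End}(f)$ be the ring of additive polynomials over $\mathbb K$ commuting with $f$. Suppose $a,b\in L(C)$ are simultaneously torsion at infinitely many $\lambda\in C(L)$. Then $\theta(a)=\theta'(b)$ for some $\theta,\theta'\in\operatorname{End}(f)$, not both zero.*

Here torsion means preperiodic. Theorem B applies to every family $\phi$ of Drinfeld $A$-modules with injective structure map $A\to L$. Indeed, take $f=\phi_T$ for a nonconstant $T\in A$. The ring $\operatorname{End}(f)$ is commutative and contains $\phi(A)$, so it equals $\operatorname{End}(\phi)$.

Apart from Theorem B and the remark in §6, I do not treat the case where both degrees are powers of $p$.

### Method

We view the local canonical heights as a single divisor $G$ on all blow-ups of a surface, in the formalism of [BFJ]. Small points and the Hodge index theorem make the two divisors proportional (compare [YZ]).

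Two facts then replace complex analysis. First, a nonnegative nef divisor bounded by a multiple of $G$ is itself a multiple of $G$ (Lemma 1). Second, Riemann–Hurwitz forces the coefficients of $G$ to have large denominators (Proposition 2). The final passage to polynomial parts follows [BD2, FG].

The proof of Theorem B uses a rescaling in the spirit of Tan Lei's similarity theorem, and Zywina's open image theorem [Zy]. It ends with a nondegeneracy argument like that of [DM].

### Conventions

All statements are unaffected by conjugation and by finite covers of $C$. We call a pair *normalized* if $f$ is monic and $f(0)=0$. Normalizing requires only a fixed point and a root of the leading coefficient. So if some conjugate of a pair is defined over an algebraically closed subfield of $\mathbb K$, every normalized conjugate is defined over that subfield.

We use the following theorem of Benedetto [Be] and Baker [Ba] about the canonical height $\hat h_f$ over the function field $L(C)/L$. It is elementary when $f$ is isotrivial.

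**(H)** *A pair $(f,a)$ is passive if and only if $\hat h_f(a)=0$. The positive values of $\hat h_f$ on $L(C)$ are bounded away from zero.*

## 2. Divisors on all models of a surface

Let $k$ be algebraically closed of characteristic $p$, and let $F/k$ be finitely generated of transcendence degree 2. A *model* is a smooth projective surface with function field $F$. A *prime* is the valuation $v=\operatorname{ord}_Z$ of an irreducible curve $Z$ on a model. For $s\in F^\times$, write $\log|s|$ for the function $v\mapsto\log|s|_v=-v(s)$.

A *b-divisor* is a $\mathbb Q$-valued function $D$ on primes such that $D_X=\sum_{Z\subset X}D(Z)Z$ is a finite sum on each model $X$. It is *nef* if every $D_X$ is nef. It is *Cartier, determined on $X$*, if $D_{X'}$ is the pullback of $D_X$ for every model $X'$ above $X$.

We use these standard facts.

* The b-divisor $\log|s|$ is Cartier and numerically trivial. Maxima and minima of Cartier b-divisors are Cartier.
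* A maximum of two nef b-divisors is nef. Indeed, if $D$ attains the maximum at $Z$, then $\max(D,D')_X-D_X$ is effective and does not contain $Z$.
* A $\mathbb Q$-valued pointwise limit of nef b-divisors, all lying between $0$ and a fixed b-divisor, is nef.
* If $\max_i\log|s_i|$ is determined on $X$, then $(s_0:\dots:s_r)$ is a morphism on $X$, and this b-divisor represents the pullback of the hyperplane class.
* For any $D$, the number $D_X^2$ does not increase under blow-up. For nef $D,D'$ the same holds for $D_X\cdot D'_X$, and we denote its limit by $D\cdot D'$. This product is nonnegative, additive and monotone in each variable.

Let $Z$ be a smooth curve on a model $X$, and let $z\in Z$. Blow up the point over $z$ on the strict transform of $Z$, $j$ times in succession, and call the last exceptional prime $v_{z,j}$. Changing the model only shifts $j$. If $D$ is determined on $X$, then for large $j$
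$$D(v_{z,j})=jD(Z)+i_z,\tag{2.1}$$
where $i_z$ is the local intersection number at $z$ of $Z$ with $D_X-D(Z)Z$.

Say that a property holds *near $Z$* if it holds at $Z$ and, for each $z$, at $v_{z,j}$ for all large $j$. Formula (2.1) gives two consequences.

**(N1)** A strict inequality between Cartier b-divisors at $Z$ holds near $Z$.

**(N2)** If a Cartier b-divisor $D$ vanishes near $Z$, then $D\cdot Z=0$. If moreover $D=\log|s|$, then $s|_Z$ has no zeros or poles, so it lies in $k^\times$.

**Lemma 1.** *Let $D,G\ge0$ be nef, with $G\neq0$ and $D\cdot G=0$. There is a rational $c\ge0$ such that $D-cG$ is Cartier and numerically trivial. If $G$ is not Cartier, then $D=cG$.*

*Proof.* Take an ample divisor $H$ on a model where $G$ is nonzero. Put $c=(D\cdot H)/(G\cdot H)$ and $N=D-cG$. On every higher model we have $N_X\cdot H=0$, so $N_X^2\le0$ by the Hodge index theorem. These numbers decrease to $D^2+c^2G^2\ge0$. Hence they all vanish, and each $N_X$ is numerically trivial. A numerically trivial exceptional divisor is zero, so $N$ is Cartier.

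Suppose $N\ne0$. Then $N^+=\max(N,0)$ is nonzero, nef and Cartier. Since $N^+\le D$, we have $N^+\cdot G=0$. The first assertion, applied to $(G,N^+)$, shows that $G$ is Cartier. ∎

## 3. The Green b-divisor

Let $f=\prod_{i=1}^d(x-\alpha_i)$ with $\alpha_i\in F$ and $\alpha_1=0$. Let $a\in F$ be non-preperiodic. Put
$$a_n=f^n(a),\qquad R=R_f=\max_i\log^+|\alpha_i|,\qquad D_n=d^{-n}\max(\log|a_n|,R).$$

For any non-archimedean absolute value, $\log|x|>R$ implies $\log|f(x)|=d\log|x|$, while $\log|x|\le R$ implies $\log|f(x)|\le dR$. Hence $D_n$ decreases to the local canonical height $G=G_a=\lim d^{-n}\log^+|a_n|$, and
$$\max(\log|a_n|,R)=\max(d^nG,R).\tag{3.1}$$
In particular, $d^nG(v)$ is an integer whenever it exceeds $R(v)$. So $G$ is $\mathbb Q$-valued, and it is a nef b-divisor.

The b-divisor $A_n=\log^+|a_n|$ is pulled back from $\mathbb P^1$, so $A_n^2=0$. Also $|A_n-d^nG|\le R$. Thus $d^{2n}G^2\le(A_n+R)^2=O(d^n)$, which gives
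$$G^2=0.\tag{3.2}$$

**Proposition 2.** *Assume $G\cdot R>0$.*

*(i) $G$ is not Cartier.*

*(ii) Let $E\ge0$ be nef and Cartier, and let $N\ge4d$ be an integer prime to $p$. There is $c>0$ such that, for every large $n$, some prime $v$ satisfies*
$$E(v)<c\,d^nG(v),\qquad d^{n+1}G(v)\in\mathbb Z\setminus N\mathbb Z.$$

*Proof.* For (i), take $E=0$. Fix a model $X_0$ determining $R$ and $E$, with a simple normal crossing divisor $\Delta$ containing the zeros and poles of the nonzero $\alpha_i$. If $G$ is Cartier, require also that it is determined on $X_0$ and supported in $\Delta$.

Work on a model above $X_0$ that determines $D_n$. Let $Z$ be a curve on it with $R(Z)>0$.

If $d^nG(Z)>R(Z)$, then $d^nD_n=\log|a_n|$ near $Z$, so $D_n\cdot Z=0$.

Otherwise choose a root $\alpha$ of $f$ with $\log|\alpha|_Z=R(Z)$, and put
$$\gamma_i=(\alpha_i/\alpha)|_Z,\qquad y=(a_n/\alpha)|_Z,\qquad \rho=(a_{n+1}/\alpha^d)|_Z=\prod_i(y-\gamma_i).$$
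The maps $(\gamma_1:\dots:\gamma_d)$ and $(\gamma_1:\dots:\gamma_d:y)$ on $Z$ have degrees $R\cdot Z$ and $d^nD_n\cdot Z$. If $d^nG(Z)<R(Z)$, then (3.1) gives $\log|a_{n+1}|_Z<dR(Z)$. So $\rho=0$, the function $y$ equals some $\gamma_i$, and $d^nD_n\cdot Z=R\cdot Z$.

Call $Z$ *$n$-critical* if $d^nG(Z)=R(Z)>0$. Expanding $D_n\cdot R\ge G\cdot R$, we obtain
$$\sum_{Z\ n\text{-critical}}R(Z)\,(D_n\cdot Z)\ge G\cdot R-d^{-n}R^2 .$$
On the other hand, $\sum_ZE(Z)(D_n\cdot Z)\le D_0\cdot E$. Fix $c>2(D_0\cdot E)/(G\cdot R)$. For large $n$ there is then an $n$-critical $Z$ with $D_n\cdot Z>0$ and $E(Z)<cR(Z)$.

A prime is $n$-critical for at most one $n$, and only finitely many curves of $X_0$ have $R>0$. So for large $n$ our curve $Z$ is contracted to a point of $X_0$. Therefore $Z\cong\mathbb P^1$, the $\gamma_i$ are constants that include $0$ and $1$, and $y$ is nonconstant.

Now use the model obtained from $X_0$ by blowing up the centre of $Z$ until $Z$ appears. There $Z$ meets the rest of the total transform of $\Delta$ in at most two points. Let $z$ be any other point of $Z$. By (2.1), (3.1) and (N1), for large $j$,
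$$d^{n+1}G(v_{z,j})=\log|a_{n+1}|_{v_{z,j}}=j\,dR(Z)-\operatorname{ord}_z\rho,\qquad E(v_{z,j})<c\,d^nG(v_{z,j}).$$

If $G$ were Cartier, we would have $G(v_{z,j})=jG(Z)$, so $\operatorname{ord}_z\rho=0$ outside two points. But $\rho$ has a zero or pole at every point of $y^{-1}\{0,1,\infty\}$. This proves (i).

If (ii) fails for this $n$, then $N$ divides $\operatorname{ord}_z\rho$ outside two points. Write $y=y_0^{p^i}$ with $y_0$ separable of degree $m$. At a point $z\in y_0^{-1}\{0,1,\infty\}$ with ramification index $e_z$, we have $|\operatorname{ord}_z\rho|=p^i\mu e_z$ for some $1\le\mu\le d$. So $e_z\ge N/d\ge4$ with at most two exceptions, and
$$\#y_0^{-1}\{0,1,\infty\}\le2+3m/4.$$
Riemann–Hurwitz gives $\sum(e_z-1)\le2m-2$, so this set has at least $m+2$ points. This is a contradiction. ∎

## 4. Small points

Let $L=\overline{k(t)}$. Let $(f,a)$ and $(g,b)$ be normalized active pairs of arbitrary degrees $d$ and $e$, with roots $\alpha_i$ and $\beta_j$. Let $F\subset \mathbb K$ be any finitely generated extension of $k(t)$ containing
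$$\mathcal A=\{\alpha_i,\beta_j,a,b\}.$$
After passing to a cover of $C$ we may assume $F\subset L(C)$. The field $F$ has transcendence degree 2 over $k$. Places of $L(C)/L$ restrict to multiples of primes of $F$, so $G_a$ and $G_b$ are nonzero by (H).

**Proposition 3.** *Suppose $\hat h_{f_\lambda}(a(\lambda))+\hat h_{g_\lambda}(b(\lambda))\to0$ along a sequence of distinct parameters. Then one of the following holds.*

*(a) $k(\mathcal A)$ has transcendence degree 1 over $k$.*

*(b) $G_a\cdot R_f>0$ and $G_b\cdot R_g>0$, the b-divisor $G_a$ is not Cartier, and $G_b=cG_a$ with $c\in\mathbb Q_{>0}$.*

*Proof.* We first show that $G_a\cdot G_b=0$. Suppose not. Let $M_n$ be the sum of the b-divisors $D_n$ attached to the two pairs, and put $H=R_f+R_g+\log^+|t|$. Choose a rational $\eta>0$ with $\eta M_0\cdot H<G_a\cdot G_b$, and then choose $n$ with $2^{-n}<\eta$.

Since $M_n^2\ge2G_a\cdot G_b$ and $M_n\le M_0$, both $(M_n-\eta H)^2$ and $(M_n-\eta H)\cdot M_n$ are positive. Take a model $X$ determining all these Cartier b-divisors. By Riemann–Roch, $M_n-\eta H$ is big on $X$. So it has nonnegative degree on all but finitely many curves.

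A parameter $\lambda$ defines a curve $Z_\lambda\subset X$ dominating the $t$-line, and $\lambda\mapsto Z_\lambda$ is finite-to-one. Suppose $\max\log|s_i|$ is determined on $X$. For all but finitely many $\lambda$, the Weil height of $(s_0(\lambda):\dots:s_r(\lambda))$ is then
$$\frac{(\max\log|s_i|)\cdot Z_\lambda}{\log^+|t|\cdot Z_\lambda}.$$
Apply (3.1) to the specialized pairs and sum over places. For all but finitely many $\lambda$ we get
$$\hat h_{f_\lambda}(a(\lambda))+\hat h_{g_\lambda}(b(\lambda))\ge\frac{(M_n-\eta R_f-\eta R_g)\cdot Z_\lambda}{\log^+|t|\cdot Z_\lambda}\ge\eta .$$
This contradicts the hypothesis. Hence $G_a\cdot G_b=0$.

If $G_a\cdot R_f$ and $G_b\cdot R_g$ are both positive, Proposition 2(i) and Lemma 1 give (b).

Suppose instead that, say, $G_a\cdot R_f=0$. For $s\in\{\alpha_i,a\}$ we have $\log^+|s|\le G_a+R_f$, so $\log^+|s|\cdot G_a=0$. Some such $s$ is nonconstant. By Lemma 1, $G_a$ is Cartier, and hence so is $G_b$. Proposition 2(i) now gives $G_b\cdot R_g=0$.

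By Lemma 1 again, $\log^+|s|$ is numerically a multiple of $G_a$ for every $s\in\mathcal A$. So $\log^+|s|\cdot\log^+|s'|=0$ for all $s,s'\in\mathcal A$. This means that the map $(s,s')$ to $\mathbb P^1\times\mathbb P^1$ is not dominant, which gives (a). ∎

## 5. Proof of Theorem A′

Case (a) of Proposition 3 is (F) over $k$. It therefore suffices to deduce (R) from (b), when $d$ and $e$ are not both powers of $p$.

### Step 1. The degrees are multiplicatively dependent

Let $\ell\ne p$ be a prime number. Apply Proposition 2(ii) with $E=R_g$ and $N$ a power of $\ell$. We obtain primes $v_n$ with
$$\operatorname{ord}_\ell G_a(v_n)\le-n\operatorname{ord}_\ell d+O(1).\tag{5.1}$$
They also satisfy $e^mG_b(v_n)>R_g(v_n)$ for some $m=n\log d/\log e+O(1)$. Then $e^mG_b(v_n)$ is an integer. Comparing with (5.1) gives
$$\frac{\operatorname{ord}_\ell d}{\log d}\le\frac{\operatorname{ord}_\ell e}{\log e}.$$
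By symmetry equality holds for all $\ell\ne p$. It then holds for $\ell=p$ too, because on each side the sum over all $\ell$, weighted by $\log\ell$, is 1. So $d$ and $e$ have a common power.

Replace $f$ and $g$ by iterates of the same degree $d=qs$, where $q\ge1$ is a power of $p$, $p\nmid s$ and $s>1$. Keep the original $\alpha_i,\beta_j,R_f,R_g$. The b-divisors $G_a,G_b$ are unchanged, (3.1) remains valid, and the roots of the new $f$ and $g$ still satisfy $\log|x|\le R_f$ and $\log|x|\le R_g$ respectively.

### Step 2. The two orbits agree to high order

Choose positive integers $A,B$ with $AG_a=BG_b$, and call this b-divisor $G$. Put
$$E=AR_f+BR_g,\qquad \Omega=\{v:G(v)>0\},\qquad \Omega_n=\{d^nG>E\}=\{A\log|a_n|>E\}.$$
The sets $\Omega_n$ increase to $\Omega$. At each $v\in\Omega_n$ the function $u_n=a_n^A/b_n^B$ is a unit, and
$$u_{n+1}=u_n^d(1+\epsilon_n),\qquad v(\epsilon_n)\ge\min(d^nG_a-R_f,\ d^nG_b-R_g)(v)>0.\tag{5.2}$$

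Fix $v_0\in\Omega_{n_0}$. For $n\ge n_0$, the residue $\zeta_n$ of $u_n$ at $v_0$ lies in $k^\times$, by (N1) and (N2). Also $\zeta_{n+1}=\zeta_n^d$. On $\Omega_n$ put $w_n(v)=v(u_n-\zeta_n)\in[0,\infty]$.

**Claim.** *For every $v\in\Omega$ we have $\liminf w_n(v)/d^n>0$.*

Fix $v\in\Omega$, and choose $\kappa>0$ with $v(\epsilon_n)\ge\kappa d^n$ for large $n$. By (5.2), $w_n(v)$ is either eventually zero or eventually positive. In the second case $v(u_n^d-\zeta_n^d)=qw_n(v)$ for large $n$. If $qw_n(v)<\kappa d^n$ for one such $n$, then $w_{n+1}(v)=qw_n(v)$, and the inequality persists.

So either the Claim holds at $v$, or $w_n(v)/q^n$ is eventually a finite constant. Since $d>q$, the limit
$$w(v)=\lim w_n(v)/q^n\in\mathbb Z[1/p]\cup\{\infty\}$$
exists, and the Claim says that $w\equiv\infty$. Note that $w(v_0)>0$.

Suppose $w(v_1)<\infty$ for some $v_1$, and choose an integer $c$ with $cG(v_1)>w(v_1)$. Define
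$$W_n=\begin{cases}\max(cG-q^{-n}w_n,\ cd^{-n}E)&\text{on }\Omega_n,\\ cd^{-n}E&\text{elsewhere.}\end{cases}$$
With $U_n=cd^{-n}\max(A\log|a_n|,E)$, we have
$$W_n=\max\bigl(\min(U_n,\ U_n+q^{-n}\log|u_n-\zeta_n|),\ cd^{-n}E\bigr).$$
So $W_n$ is Cartier. (If $u_n=\zeta_n$ identically, it equals $cd^{-n}E$.)

We check that $W_n$ is nef. Let $Z$ be a curve on a model determining it. If $W_n(Z)=cd^{-n}E(Z)$, then $W_n-cd^{-n}E$ is effective and does not contain $Z$, so $W_n\cdot Z\ge0$. Otherwise $Z\in\Omega_n$, and near $Z$ we have
$$W_n=cd^{-n}A\log|a_n|+q^{-n}\log|u_n-\zeta_n|.$$
Then $W_n\cdot Z=0$ by (N2).

Since $0\le W_n\le c\max(G,E)$, the limit $W$ is nef. It equals $\max(cG-w,0)$ on $\Omega$ and $0$ elsewhere. Thus $W\le cG$, and $W\cdot G=0$ by (3.2). Lemma 1 gives $W=c'G$, and $c'>0$ because $W(v_1)>0$.

Therefore $w=(c-c')G$ on all of $\Omega$. Evaluating at $v_0$ shows that $c\neq c'$. So $G$ takes its values in $(c-c')^{-1}\mathbb Z[1/p]$. This contradicts (5.1) for a prime $\ell$ dividing $s$, and the Claim follows.

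### Step 3. An exact identity

Fix a model $X$ with $G_X\ne0$, and let $S$ be the finite set of its curves lying in $\Omega$. By the Claim there is $\kappa>0$ with $w_n(Z)\ge\kappa d^nG(Z)$ for all $Z\in S$ and all large $n$. Fix $j$ with $\kappa s^j>1$.

Since $p\nmid s$, the binomial series defines monic Laurent series in $1/x$,
$$\varphi=(f^j(x))^{A/s^j}=x^{Aq^j}+\cdots,\qquad \psi=(g^j(x))^{B/s^j}=x^{Bq^j}+\cdots .$$
At each prime they converge for large $|x|$. Let $\Phi$ and $\Psi$ be their polynomial parts. These have coefficients in the ring generated over $k$ by the coefficients of $f$ and $g$. Put $\xi_n=\zeta_n^{q^j}$.

Let $Z\in S$ and let $n$ be large. In the completion at $Z$, the quotient $\varphi(a_n)/\psi(b_n)$ has residue $\xi_n$, and its $s^j$-th power is $u_{n+j}$. Since $\xi_n^{s^j}=\zeta_{n+j}$, we get
$$\operatorname{ord}_Z\bigl(\varphi(a_n)-\xi_n\psi(b_n)\bigr)=w_{n+j}(Z)-q^jd^nG(Z)\ge(\kappa s^j-1)q^jd^nG(Z).$$
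This tends to infinity. So do the orders of $(\varphi-\Phi)(a_n)$ and $(\psi-\Psi)(b_n)$.

Hence the rational function $\Phi(a_n)-\xi_n\Psi(b_n)$ vanishes along each $Z\in S$ to an order tending to infinity. Along every other curve of $X$ we have $\log|a_n|\le R_f$ and $\log|b_n|\le R_g$, so its poles are bounded by a divisor independent of $n$. A principal divisor has degree zero against an ample class. Therefore
$$\Phi(a_n)=\xi_n\Psi(b_n)\quad\text{for all large }n.\tag{5.3}$$

### Step 4. The relation

We first show that the orbit $\{(a_n,b_n)\}$ is not Zariski dense in $\mathbb A^2_{\mathbb K}$. If it were, then (5.3) and $\xi_{n+1}=\xi_n^d$ would give
$$\Phi(f(x))\,\Psi(y)^d=\Phi(x)^d\,\Psi(g(y)),$$
and hence $\Phi\circ f=\Phi^d$. The set of roots of $\Phi$ would then be totally invariant, so each root $\sigma$ would satisfy $f-\sigma=(x-\sigma')^d$ for some root $\sigma'$.

Because $s>1$, the coefficient of $x^{d-q}$ determines $\sigma'$. So there is only one root, and $f=\sigma+(x-\sigma)^d$. All preperiodic points of $f$ then lie in $\sigma+k$. These include $0$ and the $\alpha_i$, so $R_f=0$. This contradicts (b).

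Thus there is an irreducible curve $Y$, invariant under some $(f^r,g^r)$, which contains $(a_n,b_n)$ for all $n\in n_1+r\mathbb N$. We may take $n_1$ large. Both coordinates $x,y$ are nonconstant on $Y$.

Next, $\Phi(x)/\Psi(y)$ is constant on $Y$. Otherwise there would be an irreducible polynomial $P$, involving its second variable, with $P(\xi_n,a_n)=0$ for these $n$. The coefficients of the nonzero polynomials $P(\xi,\cdot)$, for $\xi\in k$, lie in a finite-dimensional $k$-vector space. An extension of $v_0$ takes only finitely many values on that space. So the roots of these polynomials are bounded at $v_0$, whereas $|a_n|_{v_0}\to\infty$. In particular, the sequence $\xi_n$ is eventually periodic.

The field $\mathbb K(x)\cap\mathbb K(y)\subset\mathbb K(Y)$ therefore contains $\Phi(x)=\xi_{n_1}\Psi(y)$. By Lüroth's theorem it equals $\mathbb K(z)$ for some $z$. The function $\Phi(x)$ has a single pole on the $z$-line, which we place at $z=\infty$. Then $z=\pi(x)=\varpi(y)$ for polynomials $\pi,\varpi$.

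This field is stable under pullback by $(f^r,g^r)$. So $\pi\circ f^r=h\circ\pi$ and $\varpi\circ g^r=h\circ\varpi$ for a rational function $h$, which must be a polynomial. Replacing $\pi$ and $\varpi$ by $\pi\circ f^{n_1}$ and $\varpi\circ g^{n_1}$ gives (R). ∎

## 6. Proofs of Theorem A and the Corollary

**Necessity.** Normalize the pairs. Assume that they share infinitely many preperiodic parameters and that (F) fails. Then $\mathbb F_p(\mathcal A)$ contains elements $x_1\notin L$ and $x_2$ that are algebraically independent over $\mathbb F_p$.

Scale their irreducible relation over $L$ so that one coefficient is 1. Some other coefficient $t$ is then transcendental over $\mathbb F_p$. Extending $t$ to a transcendence basis of $L$, we find an algebraically closed $k\not\ni t$ with $L=\overline{k(t)}$.

An irreducible relation between $x_1$ and $x_2$ over $k$ would remain irreducible over $L$, which would force $t\in k$. So case (a) of Proposition 3 fails, and §5 gives (R).

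**Sufficiency.** In case (F), after a finite cover, both pairs are pulled back from a curve $C_0$ over $\overline{\mathbb F}_p$ by a nonconstant map. Up to finite sets, both sets of preperiodic parameters equal the preimage of $C_0(\overline{\mathbb F}_p)$, which is infinite.

In case (R), both sets agree with $\operatorname{Prep}(h,\pi(a))$ up to a finite set. It remains to show that $\operatorname{Prep}(f,a)$ is infinite for a normalized active pair. This is clear if $f=x^d$. Otherwise let $\alpha\ne0$ be a root of $f$; we argue as in [LN2, Theorem 4.3].

If $\operatorname{Prep}(f,a)$ were finite, the zeros of all the functions $a_n-\alpha$ would lie in a finite subset $S$ of the complete curve. Their degrees tend to infinity by (H). Apply the pigeonhole principle to blocks of $|S|+1$ consecutive indices. We find $\lambda\in S$ and $1\le i\le|S|$ such that $a_n$ and $a_{n+i}$ both tend to $\alpha$, $\lambda$-adically, along a subsequence. Then $f^i(\alpha)=\alpha$, contradicting $f^i(\alpha)=0$. ∎

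**Proof of the Corollary.** Normalize $f$ and $g$ over $L$, and let $a,b$ be the coordinate functions on $V$. Both pairs are active.

If (F) holds, the algebraic closure of the field in (F) contains $a\notin L$, so it meets $L$ in $\overline{\mathbb F}_p$. Hence $f$ and $g$ are defined over $\overline{\mathbb F}_p$. So is $V$, because $a$ and $b$ are algebraically dependent over $\mathbb F_p$.

Otherwise (5.3) holds for suitable iterates, with $\Phi,\Psi\in L[x]$ and only finitely many values $\xi_n\in L$. Since $(a,b)$ is the generic point of $V$, the orbit of $V$ under these iterates is finite. ∎

**Remark.** If $f$ is conjugate to a polynomial over $\overline{\mathbb F}_p$, then $R_f=0$ and case (b) cannot occur. In that situation (F) is necessary and sufficient in all degrees.

For example, let $q$ be a power of $p$. Translating by a fixed point $\mu$ conjugates $x^q+\lambda$ to $x^q$, and turns constant marked points $\alpha,\beta$ into $\alpha-\mu,\beta-\mu$. Condition (F) becomes $\alpha-\beta\in\overline{\mathbb F}_p$. So the additional exceptional case found in [Gh] is an instance of (F).

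## 7. Proof of Theorem B

### 7.1. Setup

We may assume that $a$ and $b$ are not torsion. Both pairs are then active. After a cover of $C$ and a scaling of $x$, the polynomial $f$ is monic of degree $d=p^r$, and its roots $\alpha_i$ and all its endomorphisms are defined over $L(C)$.

All these data are defined over $F_0=K_0(C)$ for a finitely generated field $K_0\subset L$. The torsion parameters are algebraic over $K_0$, so we may assume $L=\overline{K_0}$. Choose an algebraically closed $k\not\ni T$ with $L=\overline{k(T)}$.

Fix a common torsion parameter $\lambda_0$ at which $a$, $b$ and the $c_i$ are regular. Apply a suitable nonzero element of $\mathbb F_p[f]$ to both $a$ and $b$, so that $a(\lambda_0)=b(\lambda_0)=0$. By symmetry we may assume that $b/a$ is regular at $\lambda_0$. Put $\gamma=(b/a)(\lambda_0)$.

The field $k(\mathcal A)$ contains $T$ and is not contained in $L$, so it has transcendence degree 2. Thus case (b) of Proposition 3 holds for every choice of $F$. The b-divisor $G=G_a$ is not Cartier, and $G_b=cG$.

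Call an absolute value $v$ on $\mathbb K$ *divisorial* if its restriction to $F$ is equivalent to that of a prime. This does not depend on $F$. The functions $R=R_f$ and $G$ are defined at such $v$ by the same formulas. From now on, $\Omega$ is the set of divisorial $v$ with $G(v)>0$.

Let $\tau(x)=x^p$. Give the skew field $\mathbb K((\tau^{-1}))$ the norm $\|\theta\|=p^{\deg_\tau\theta}$. Following Drinfeld and Yu (see [Zy]), choose
$$u=1+u_1\tau^{-1}+u_2\tau^{-2}+\cdots\quad\text{with}\quad uf=\tau^ru.$$
The coefficients are found recursively from equations $u_i^d-u_i=(\text{earlier terms})$, and they are integral over $k[c_1,\dots,c_r,T]$. The centralizer of $f$ is
$$\mathcal D=u^{-1}\,\mathbb F_d((\tau^{-1}))\,u.$$
Its closed balls are compact.

For $v\in\Omega$ and $P,Q\in\mathbb K[\tau,\tau^{-1}]$, put
$$N_v(P,Q)=\limsup_{n\to\infty}\frac{\log^+|P(a_n)+Q(b_n)|_v}{d^nG(v)}.$$
This function satisfies the ultrametric inequality, and
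$$N_v(P,0)=\|P\|,\qquad N_v(0,Q)=c\|Q\|,\qquad N_v(\theta P,\theta Q)=\|\theta\|\,N_v(P,Q).$$
It therefore extends by continuity to $\mathbb K((\tau^{-1}))^2$, with the same properties. For $\omega\in\mathcal D$ put
$$\delta_v(\omega)=N_v(-\omega,1)=N_v(-u\omega,u).$$

Given a rational $\varepsilon>0$, let $(P,Q)$ be obtained from $(-u\omega,u)$ by discarding all terms of norm at most $\varepsilon/\max(1,c)$. Put $S_n=P(a_n)+Q(b_n)$.

**Lemma 4.** *The number $\delta(\omega)=\delta_v(\omega)$ is independent of $v\in\Omega$. If $\varepsilon<\delta(\omega)$, there is $M\ge1$ such that, whenever $d^nG(v)>MR(v)$,*
$$\log|S_n|_v=\delta(\omega)\,d^nG(v),\qquad |S_{n+1}-S_n^d|_v<|S_n^d|_v.\tag{7.1}$$

*Proof.* Since $u\omega f=\tau^ru\omega$ and $uf=\tau^ru$, both $\|Pf-\tau^rP\|$ and $c\|Qf-\tau^rQ\|$ are at most $d\varepsilon$. By integrality, $\log|\cdot|$ of each coefficient involved is at most a multiple of $R$. So there is an integer $M_0$, independent of $n$, such that
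$$\log|S_{n+1}-S_n^d|\le dB_n,\qquad\text{where } B_n=\varepsilon d^nG+M_0R.$$

Enlarge $F$ to contain all the $S_n$. A finite extension suffices, because $F^{1/p}/F$ is finite. The b-divisors $W_n=d^{-n}\max(\log|S_n|,B_n)$ are nef and decreasing. If $\log|S_n|>B_n$ at a prime, this inequality persists and $W_n$ is constant there from then on. At all other primes $W_n\to\varepsilon G$.

The limit $W$ is therefore a nef b-divisor. It is bounded by a multiple of $G$, since $\log|S_n|$ is bounded by a fixed multiple of $d^nG+R$. By (3.2) and Lemma 1, $W$ is a multiple of $G$. But on $\Omega$ we have $W(v)/G(v)=\max(\delta_v(\omega),\varepsilon)$. Letting $\varepsilon\to0$ proves the first assertion.

Finally, suppose $(\delta(\omega)-\varepsilon)d^nG>M_0R$ at $v$. Then $d^nW_n\ge d^nW>B_n$ there. So $\log|S_n|>B_n$ and $W_n=W$ at $v$, which gives (7.1). ∎

### 7.2. Rescaling at a torsion parameter

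**Lemma 5.** *There is a unique $\omega\in\mathcal D$ with $\delta(\omega)=0$.*

*Proof.* Uniqueness follows from $\|\omega-\omega'\|\le\max(\delta(\omega),\delta(\omega'))$.

The function $\delta$ is continuous and satisfies $\|\omega\|\le\max(\delta(\omega),c)$. So it attains its minimum at some $\omega$. Suppose that this minimum, denoted $\delta$, is positive. Fix $\varepsilon<\delta$, and take $P,Q,S_n,M$ as in Lemma 4. After passing to a cover of $C$ and lifting $\lambda_0$, the coefficients of $P$ and $Q$ lie in $L(C)$. By integrality they are regular at $\lambda_0$.

Fix an absolute value on $L$, trivial on $k$, with $|T|>1$. Its value group is $\Gamma=|T|^{\mathbb Q}$. Expand functions in a local parameter at $\lambda_0$, and take Gauss norms of small discs. For each small $\rho\in\Gamma$ this gives an absolute value $v_\rho$ on $L(C)$, which we extend to $\mathbb K$, with two properties:

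* On $L(a)$ it is the Gauss norm with $|a|=\rho$. In particular it is divisorial.
* If $s$ is regular at $\lambda_0$, then $|s-s(\lambda_0)|_{v_\rho}\to0$ as $\rho\to0$. In particular $R(v_\rho)$ stays bounded.

The sequence $f^n(T^{-n}x)$ converges uniformly when $x$ and the $c_i$ are bounded. Indeed, consecutive terms differ by $f^n(y)$ with $|y|=O(|T|^{-pn})$, and $|f^n(y)|=|T^ny|$ for such $y$ when $n$ is large. At $\lambda_0$ the limit is the Drinfeld exponential $\exp(x)$, a nonzero entire additive series.

Fix $t\in\Gamma$. Put $v(t,n)=v_{t|T|^{-n}}$ and $x_n=T^na$, so that $|x_n|=t$ at $v(t,n)$. By uniform convergence, the quantities
$$a_n-\exp(x_n),\qquad b_n-\exp(\gamma x_n),\qquad S_n-\Sigma(x_n)$$
have absolute values at $v(t,n)$ tending to zero. Here
$$\Sigma(x)=P_{\lambda_0}(\exp x)+Q_{\lambda_0}(\exp\gamma x)=\sum_{i\ge-i_0}\sigma_ix^{p^i}.$$

Write $|\cdot|_t$ for the Gauss norm of radius $t$. For all large $t\in\Gamma$ and all $n\ge n(t)$, we have $d^nG=\log|\exp|_t>MR$ at $v(t,n)$. Then (7.1) gives
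$$|\Sigma|_t=|\exp|_t^{\delta}.$$
Both $\log|\Sigma|_t$ and $\log|\exp|_t$ are piecewise linear in $\log t$, with slopes in $p^{\mathbb Z}$. Hence $\delta=p^i$ for some $i\in\mathbb Z$.

By (7.1), the function $S_n/a_n^{\delta}$ is a unit wherever $\log|a_n|>MR$. By (N1) and (N2), applied in a finite extension of $F$, its residue at each such $v$ lies in $k^\times$. So for each large $t\in\Gamma$ there is $\zeta(t)\in k^\times$ with
$$|\Sigma-\zeta(t)\exp^\delta|_t<|\exp^\delta|_t .$$
For large $n$, this $\zeta(t)$ is the residue of $S_n/a_n^\delta$ at $v(t,n)$.

Take any monomial of $\exp^\delta$ whose norm at radius $t$ is maximal. Then $\zeta(t)$ is the residue of the ratio of the corresponding coefficients of $\Sigma$ and $\exp^\delta$. Each monomial is maximal on a closed interval of radii, and consecutive intervals share an endpoint in $\Gamma$. So $\zeta(t)=\zeta$ is independent of large $t$.

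Now fix $t$ and then $n$ large, and put $v=v(t,n)=v(t|T|,n+1)$. At $v$, both $S_n/a_n^\delta$ and $S_{n+1}/a_{n+1}^\delta$ have residue $\zeta$. By (7.1), the second residue is the $d$-th power of the first. So $\zeta\in\mathbb F_d$, and $S_m/a_m^\delta$ has residue $\zeta$ at $v$ for all $m\ge n$.

Put $\omega'=\omega+u^{-1}\zeta\tau^iu\in\mathcal D$. Let $S'_m$ be its sequence for the same $\varepsilon$. At $v$ we have $S'_m=S_m-\zeta a_m^\delta(1+o(1))$, so
$$\log|S_m'|_v<\delta d^mG(v)\quad\text{for large }m.$$
By minimality $\delta(\omega')\ge\delta>\varepsilon$. This contradicts (7.1) for $\omega'$. ∎

### 7.3. Conclusion

Let $\omega$ be given by Lemma 5. By (H), some $v\in\Omega$ is trivial on $L$. Every $\sigma\in\operatorname{Aut}(\mathbb K/F_0)$ preserves $L=\overline{K_0}$ and fixes $f,a,b$. So $v\circ\sigma^{-1}$ also lies in $\Omega$, and
$$\delta_{v\circ\sigma^{-1}}(\sigma\omega)=\delta_v(\omega)=0.$$
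By Lemmas 4 and 5, $\sigma\omega=\omega$.

Let $\mathcal E=\operatorname{End}(f)\otimes_{\mathbb F_p[T]}\mathbb F_p((1/T))$. This is a subfield of $\mathcal D$, which is a central division algebra over $\mathbb F_p((1/T))$. Let $\mathcal B$ be the centralizer of $\mathcal E$ in $\mathcal D$. We use the following theorem.

**Theorem** (Zywina [Zy, Theorem 1.2]). *Let $f$ define a Drinfeld module of generic characteristic over a finitely generated field $F_0$. For $\sigma$ in the Weil group of $F_0$, acting on $\overline{\mathbb F}_p$ as $\tau^{\deg\sigma}$, put $\rho_\infty(\sigma)=\sigma(u)^{-1}\tau^{\deg\sigma}u\in\mathcal D^\times$. Then the image of $\rho_\infty$ contains an open subgroup of $\mathcal B^\times$.*

Since $u\omega u^{-1}$ has coefficients in $\mathbb F_d$, we have
$$\rho_\infty(\sigma)\,\omega\,\rho_\infty(\sigma)^{-1}=\sigma\omega=\omega.$$
An open subgroup of $\mathcal B^\times$ spans $\mathcal B$ over $\mathbb F_p((1/T))$, so $\omega$ centralizes $\mathcal B$. The double centralizer theorem gives $\omega\in\mathcal E$.

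The quotient $\mathcal E/\operatorname{End}(f)$ is compact. So for any $\eta>0$ there are $\theta'=f^i-f^j$ with $i>j$, and $\theta\in\operatorname{End}(f)$, such that $\|\theta'\omega-\theta\|<\eta$. Since
$$(-\theta,\theta')=\theta'\cdot(-\omega,1)+(\theta'\omega-\theta,0),$$
we get $N_v(-\theta,\theta')<\eta$ for all $v\in\Omega$.

Put $y=\theta'(b)-\theta(a)\in L(C)$, so that $f^n(y)=\theta'(b_n)-\theta(a_n)$. At a place of $L(C)/L$ where $G>0$, the local canonical height of $y$ is at most $\eta G$. At any other place it is zero, because the orbits of $a$ and $b$ are both bounded there. Hence
$$\hat h_f(y)\le\eta\,\hat h_f(a).$$

For small $\eta$, (H) shows that $(f,y)$ is passive. But $y(\lambda)$ is torsion for infinitely many $\lambda$, so $y$ is torsion. If $0\neq\chi\in\mathbb F_p[f]$ kills $y$, then $\chi\theta(a)=\chi\theta'(b)$ with $\chi\theta'\ne0$. ∎
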